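\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{conj}[thmintro]{Conjecture}
\newtheorem{corintro}[thmintro]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}

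\begin{document}

\title[Unitarity and Hecke algebras]{Unitarity and Hecke algebras\\
for Bernstein components of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The finite length representations of a reductive group $G$ over a non-archimedean local field are
described by graded Hecke algebras, whose parameters are the poles of Harish-Chandra's
$\mu$-functions. That this description respects unitarity has so far been shown with types, which
are not known to exist in general. We develop a method that works for every $G$, every Bernstein
block and every residual characteristic.

We prove that an irreducible standard representation is unitary if and only if its Hecke algebra
module is unitary. This reduces the generic unitary dual of every quasi-split $p$-adic group to
graded Hecke algebras. For the principal series of an arbitrary reductive group we obtain the whole
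unitary dual in this way, and we show that Aubert duality preserves unitarity. For the other blocks
we reduce these last two statements to an inequality between multiplicities of $K$-types.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G$ be a connected reductive group over a non-archimedean local field $F$ of residual
characteristic $p$. Solleveld \cite{SolEnd} attached Hecke algebras to all Bernstein blocks of $G$,
and in \cite{SolPar} he computed their parameters in many cases. For tame groups the parameters were
determined by Ohara \cite{Oha}. These numbers tell us where parabolic induction is reducible. One
expects that they also answer a much harder question: \emph{which representations of $G$ are
unitary?}

To formulate this, let $\sigma$ be an irreducible unitary supercuspidal representation of a Levi
subgroup $M$. Let $\Rep(G)_\sigma$ be the category of finite length representations whose
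constituents have cuspidal support $(M,\sigma\otimes\chi)$, with $\chi$ a positive unramified
character. Every irreducible representation lies in such a category. By \cite{SolEnd} there is an
equivalence
\[
\mc F : \{\text{finite dimensional $\HH_\sigma$-modules with real weights}\}
\longrightarrow \Rep(G)_\sigma ,
\]
where $\HH_\sigma$ is a graded Hecke algebra, extended by a twisted group algebra. Its root system
$\Sigma_\sigma$ and its parameters $k_\alpha$ are read off from the zeros and poles of the
$\mu$-functions. The algebra has a standard involution, so it makes sense to speak of unitary modules.

\begin{conj}\label{conj:A}
An irreducible $\HH_\sigma$-module $Y$ with real weights is unitary if and only if $\mc F(Y)$ is unitary.
\end{conj}

This implies the conjecture, going back to Bernstein, that Aubert duality \cite{Aub} preserves
unitarity. Conjecture \ref{conj:A} is far from formal, because an equivalence of categories carries no
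information about positivity.

For Iwahori-spherical representations the transfer of unitarity is due to Barbasch and Moy
\cite{BaMo1,BaMo2}, who adapted Vogan's signature characters \cite{Vog}. Barbasch and Ciubotaru
\cite{BaCi2} and Ciubotaru \cite{Ciu2} extended it to blocks that have a suitable type. In those
papers the Hecke algebra module is the multiplicity space of a representation of a compact subgroup,
so it inherits an inner product from the $G$-representation. Types and their Hecke algebras are
available for all blocks when $G$ is tame and $p$ does not divide the order of the Weyl group
\cite{AFMO}, and for various classical groups. For small $p$ it is not even known that supercuspidal
representations are compactly induced \cite{LNY}, and Roche's types for the principal series
\cite{Roc} come with restrictions on $p$. Opdam and Solleveld \cite{OpSo} compared Hermitian duals
for the known equivalences with affine Hecke algebras.

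Our first result has no hypothesis on $G$, $F$ or $\sigma$. Recall that a standard representation is
one that is induced from an irreducible tempered representation twisted by a strictly dominant
positive character.

\begin{thmintro}\label{thm:B} \textup{(see Corollary \ref{cor:forms} and Theorem \ref{thm:standard})}
\enuma{
\item The functor $\mc F$ induces a bijection between invariant Hermitian forms on $Y$ and on $\mc F(Y)$.
\item Suppose that $\mc F(Y)$ is an irreducible standard representation. Then $\mc F(Y)$ is unitary if
and only if $Y$ is unitary.
}
\end{thmintro}

Whether $Y$ is unitary can be seen from its restriction to the ordinary graded Hecke algebra
$\HH(\Sigma_\sigma,k)$. So the complementary series of $G$ are controlled by the parameters studied in
\cite{SolPar}, and the unknown 2-cocycles of \cite{SolEnd} do not affect them. Generic representations
are standard by \cite{HeMu,HeOp}, which gives:

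\begin{corintro}\label{cor:C} \textup{(see Corollary \ref{cor:generic})} \\
Let $G$ be any quasi-split group over a $p$-adic field. A generic irreducible representation $\mc F(Y)$
is unitary if and only if the $\HH(\Sigma_\sigma,k)$-module $Y$ is unitary.
\end{corintro}

The generic unitary dual of quasi-split classical groups was found by Lapid, Mui\'c and Tadi\'c
\cite{LMT}. For graded Hecke algebras with equal parameters it is known as well, see \cite{BaCi1} and
the references there. Corollary \ref{cor:C} carries such results over to exceptional groups, also when
$\sigma$ is wildly ramified and nothing is known about its construction.

For the principal series we can treat all representations.

\begin{thmintro}\label{thm:D} \textup{(see Theorem \ref{thm:ps})} \\
Let $M$ be a minimal Levi subgroup of an arbitrary reductive $F$-group. Then Conjecture \ref{conj:A}
holds for every $\sigma$, and Aubert duality preserves unitarity in $\Rep(G)_\sigma$.
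\end{thmintro}

The proofs start from Bernstein's progenerator. We equip it with a nondegenerate Hermitian form with
values in the Hecke algebra, which transports forms from $Y$ to $\mc F(Y)$. By construction this
transport preserves positivity on unitary principal series. It could still turn a positive form on a
discrete series representation $\delta$ into a negative one, and we record that with a sign
$\epsilon(\delta)$. In Theorem \ref{thm:B} these signs cancel. In general they are the only
obstruction, and they are constrained by a statement that does not involve Hermitian forms at all.

\begin{thmintro}\label{thm:E} \textup{(see Theorems \ref{thm:plus} and \ref{thm:minus})} \\
Let $\delta$ run through the discrete series representations in $\Rep(L)_\sigma$, for all Levi
subgroups $L \supset M$.
\enuma{
\item If always $\epsilon(\delta)=1$, then Conjecture \ref{conj:A} holds for $\sigma$ and Aubert duality
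preserves unitarity in $\Rep(G)_\sigma$.
\item Let $L$ be minimal such that $\epsilon(\delta)=-1$ for some $\delta$. Then the corank of $M$ in $L$
is even and positive. Moreover every irreducible representation of a compact open subgroup of $L$ occurs
in the Aubert dual $\hat\delta$ at least as often as in $\delta$.
}
\end{thmintro}

We do not prove Conjecture \ref{conj:A} in full. What remains is to exclude the situation of Theorem
\ref{thm:E}.b when $M$ is not minimal. For minimal $M$ we exclude it in Section \ref{sec:ps}.

\section{Progenerators and graded Hecke algebras}\label{sec:setup}

Parabolic induction $I_Q^G$ and Jacquet restriction $r_Q$ are normalized. A $K$-type is an irreducible
smooth representation $\kappa$ of some compact open subgroup, and $V[\kappa]$ is the $\kappa$-isotypic
part of $V$. Sesquilinear forms are antilinear in the first variable.

Fix a parabolic subgroup $P=MU$ and an irreducible unitary supercuspidal representation $\sigma$ of $M$.
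Let $M^1$ be the subgroup of $M$ generated by its compact subgroups. We write
\[
\mf a^*=\Hom(M/M^1,\R),\qquad \sigma_\nu=\sigma\otimes e^\nu,\qquad
W=\{w\in N_G(M)/M : w\sigma\cong\sigma\},
\]
and we measure lengths with a Weyl group invariant inner product. The reduced roots $\alpha$ with
$\mu^{M_\alpha}(\sigma)=0$ form a root system $\Sigma_\sigma$. We have $W=W(\Sigma_\sigma)\rtimes R$, where
$R$ stabilizes the positive system determined by $P$. For $\alpha\in\Sigma_\sigma$ put
$x_\alpha(\nu)=\nu(h_\alpha^\vee)$, with $h_\alpha^\vee$ as in \cite[\S 1]{SolPar}. Let $k_\alpha>0$ be the
number such that $\mu^{M_\alpha}(\sigma_\nu)$ has a pole at $x_\alpha(\nu)=k_\alpha$. In the notation of
\cite{SolPar} it is $\log q_\alpha$ or $\log q_{\alpha*}$.

Let $S$ be the algebra of complex polynomial functions on $\mf a^*$. Let $\natural$ be a 2-cocycle of $R$
with values in the roots of unity, inflated to $W$. The algebra $\HH=\HH_\sigma$ is
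$\bigoplus_{w\in W}t_wS$, with
\[
t_vt_w=\natural(v,w)t_{vw},\qquad f\,t_r=t_r\,r^{-1}(f),\qquad
f\,t_{s}-t_{s}\,s(f)=k_\alpha\frac{f-s(f)}{x_\alpha}
\]
for $f\in S$, $r\in R$ and simple reflections $s=s_\alpha$. Omitting $R$ gives the subalgebra
$\HH(\Sigma_\sigma,k)$. Put $f^+(\nu)=\overline{f(-\nu)}$ and let $w_0$ be the longest element of
$W(\Sigma_\sigma)$. The standard antilinear involution \cite{BaMo2} is
\[
t_w^*=t_w^{-1},\qquad f^*=t_{w_0}\,w_0(f^+)\,t_{w_0}^{-1}.
\]

Let $\Omega\subset\mf a^*$ be a closed ball around $0$, as large as we like. Let $\mc A$ be the ring of
complex valued real analytic functions on $\Omega$, and $\mc K$ its field of fractions. We use
\[
\HH_\Omega=\HH\otimes_{S^W}\mc A^W=\bigoplus\nolimits_w t_w\mc A \quad\subset\quad
\HH_{\mc K}=\bigoplus\nolimits_w t_w\mc K .
\]
For a simple reflection $s=s_\alpha$ and for $r \in R$ put
\[
\phi_s=t_sx_\alpha-k_\alpha,\qquad \mc T_s=\phi_s\,(x_\alpha-k_\alpha)^{-1},\qquad \mc T_r=t_r .
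\]
Then $\phi_s^2=k_\alpha^2-x_\alpha^2$. By \cite[\S 5]{Lus} these elements extend to a $\mc K$-basis
$\{\mc T_w\}$ of $\HH_{\mc K}$, with $\mc T_v\mc T_w=\natural(v,w)\mc T_{vw}$ and
$f\mc T_w=\mc T_w\,w^{-1}(f)$.

Define $\pr:\HH_\Omega\to\mc A$ by $\pr(\sum t_wf_w)=f_1$. The usual invariant pairing between principal
series \cite{BaMo2} is
\[
\langle h,h'\rangle=\pr(h^*h'),\qquad\text{explicitly}\qquad
\Big\langle\sum t_wf_w,\sum t_wf'_w\Big\rangle=\sum f_w^+f'_w .
\]
It satisfies
\begin{equation}\label{eq:Tinv}
\langle h\mc T_w,h'\mc T_w\rangle=w^{-1}\langle h,h'\rangle .
\end{equation}
Indeed, an invariant pairing on the generic principal series is unique up to a scalar. So it suffices to
take $h=h'=1$ and $w$ a generator, and $\langle\phi_s,\phi_s\rangle=k_\alpha^2-x_\alpha^2$.

We turn to $G$. Restriction to a good maximal compact subgroup realizes all the $I_P^G(\sigma_\nu)$ on one
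inner product space $I$. Thus
\[
\mc N=\mc N_P=I\otimes\mc A
\]
is a $(G,\mc A)$-bimodule with fibres $I_P^G(\sigma_\nu)$. Let $K$ be a compact open subgroup whose
invariants detect the Bernstein block of $\sigma$. Let $A$ be the corresponding component of the Hecke
algebra of $K$-biinvariant functions, with its usual involution. The Bernstein centre $Z$ of the block maps
to $\mc A^W$, and we put $A_\Omega=A\otimes_Z\mc A^W$.

The analytic localization of Bernstein's progenerator is described in \cite[\S 6--9]{SolEnd}, over a
neighbourhood of $\mf a^*$ in its complexification. Passing to germs along $\Omega$, that result reads as
follows.

\begin{thm}\label{thm:Sol} \textup{\cite{SolEnd}}
For a suitable $\natural$, the action of $\mc A$ on $\mc N$ extends to a right action of $\HH_\Omega$ which
commutes with $G$, such that:
\enuma{
\item $\mc N^K$ is a Morita equivalence bimodule between $A_\Omega$ and $\HH_\Omega$.
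\item The functor $\mc F(Y)=\mc N\otimes_{\HH_\Omega}Y$ is an equivalence from the finite dimensional
$\HH$-modules with weights in $\Omega$ to the part of $\Rep(G)_\sigma$ with cuspidal support in
$\sigma_\Omega$. It matches tempered modules with tempered representations.
}
\end{thm}

In particular each $\mc N[\kappa]$ is a finitely generated projective $\HH_\Omega$-module, and $\HH_\Omega$
accounts for all $\mc A^W$-linear $G$-endomorphisms of $\mc N$. We also need two facts about $\HH$.

\begin{thm}\label{thm:temp}
\enuma{
\item Irreducible tempered $\HH$-modules are unitary.
\item There are finitely many irreducible tempered $\HH$-modules $Y_j$ with real weights. Their
restrictions to $\C[W,\natural]$ are linearly independent in the Grothendieck group.
}
\end{thm}

For $\HH(\Sigma_\sigma,k)$, part (a) follows from \cite{Opd,BaMo2}, see \cite[\S 2]{Ciu1}. It passes to $\HH$
by averaging over $R$. Part (b) is \cite[Theorem 6.5]{SolHom}, applied to a finite central extension of $R$
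on which $\natural$ becomes trivial. We write $V_j=\mc F(Y_j)$, and we take $\Omega$ so large that it
contains the weights of all $Y_j$ and the hyperplanes $x_\alpha=\pm k_\alpha$ meet its interior.

\begin{lem}\label{lem:parabolic}
\enuma{
\item If $P$ and $P'$ determine the same positive system in $\Sigma_\sigma$, then $\mc N_P\cong\mc N_{P'}$ as
$(G,\mc A)$-bimodules.
\item The length of $r_{\bar P}\,\mc F(Y)$ is $[N_G(M)/M:W]\cdot\dim Y$.
}
\end{lem}
\begin{proof}
(a) We may assume that $P$ and $P'$ are adjacent along a root $\alpha\notin\Sigma_\sigma$. By Silberger's
formula \cite[\S 1]{SolPar}, $\mu^{M_\alpha}(\sigma_\nu)$ has no zeros or poles at real $\nu$. The standard
intertwining operators $J_{P'|P}$ and $J_{P|P'}$ can only have poles at zeros of $\mu^{M_\alpha}$
\cite[\S 1]{Hei}. Their composition is a nonzero multiple of $1/\mu^{M_\alpha}$, so they are isomorphisms.

(b) By second adjointness $\dim Y$ is the number of constituents of $r_{\bar P}\mc F(Y)$ of the form
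$\sigma_\nu$. By part (a) and conjugation with $W(\Sigma_\sigma)$, this number does not depend on $P$. Hence
each conjugate of $\sigma$ contributes $\dim Y$ constituents.
\end{proof}

\section{Hermitian forms on progenerators}\label{sec:forms}

The formula $\nu\mapsto(n(-\nu),n'(\nu))_I$ defines a $G$-invariant $\mc A$-valued pairing on $\mc N$. It is
Hermitian with respect to $f\mapsto f^+$, and perfect on each $\mc N[\kappa]$. We call a pairing
\emph{admissible} if it is this one multiplied by a $c\in\mc A^\times$ with $c^+=c$ and $c(0)>0$.

\begin{lem}\label{lem:rescale}
There is an admissible pairing on $\mc N$ such that
\begin{equation}\label{eq:Ninv}
\langle n\mc T_w,n'\mc T_w\rangle=w^{-1}\langle n,n'\rangle\qquad\text{for all }w\in W .
\end{equation}
\end{lem}
\begin{proof}
Start with any admissible pairing. The $G$-representation $\mc N\otimes_{\mc A}\mc K$ is absolutely
irreducible, so
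\[
\langle n\mc T_w,n'\mc T_w\rangle=c_w\cdot w^{-1}\langle n,n'\rangle
\]
for some $c_w\in\mc K^\times$ with $c_w^+=c_w$. These satisfy $c_{vw}=c_w\,w^{-1}(c_v)$.

We claim that $c_w\in\mc A^\times$. For $r\in R$ this is clear, since $t_r$ is an automorphism of $\mc N$ and
the pairing is perfect. For a simple reflection $s=s_\alpha$ put $d=c_s(k_\alpha^2-x_\alpha^2)$. Then
$\langle n\phi_s,n'\phi_s\rangle=d\cdot s\langle n,n'\rangle$, so $d\in\mc A$. Applying this twice gives
$d\cdot s(d)=(k_\alpha^2-x_\alpha^2)^2$. The elements $k_\alpha\pm x_\alpha$ are prime in $\mc A$, so up to a unit
\[
d=(k_\alpha-x_\alpha)^m(k_\alpha+x_\alpha)^{m'}\qquad\text{with } m+m'=2 .
\]
From $d^+=d$ we get $m=m'$, which proves the claim.

At $\nu=0$ the operators $\mc T_w$ are regular and the pairing is positive definite, so $c_w(0)>0$. Let $l_w$
be the logarithm of $c_w$ which is real at $0$, and let $l$ be the average of the $l_w$. Then $l^+=l$ and
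$l=l_w+w^{-1}(l)$. Multiplying the pairing by $e^{-l}$ gives \eqref{eq:Ninv}.
\end{proof}

By a \emph{datum} we mean a choice of $P$, of an action as in Theorem \ref{thm:Sol}, and of a pairing as in
Lemma \ref{lem:rescale}.

\begin{prop}\label{prop:b}
Let $\mc M$ be a right $\HH_\Omega$-module, torsion-free over $\mc A$, with a Hermitian $\mc A$-valued pairing
that satisfies \eqref{eq:Ninv}. There is a unique map $b:\mc M\times\mc M\to\HH_\Omega$ with
\[
\pr\big(b(m,m')h\big)=\langle m,m'h\rangle\qquad\text{for all }h\in\HH_\Omega .
\]
It satisfies $b(mh,m'h')=h^*b(m,m')h'$ and $b(m',m)=b(m,m')^*$. If $\mc M$ is finitely generated projective
and the pairing is perfect, then $b$ is perfect.
\end{prop}
\begin{proof}
The pairing on $\HH_\Omega$ is perfect, so $h\mapsto\pr(h\,\cdot)$ is a bijection from $\HH_\Omega$ to
$\Hom_{\mc A}(\HH_\Omega,\mc A)$. This gives existence, uniqueness and $b(m,m'h')=b(m,m')h'$. We claim that
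\[
\langle mh,m'\rangle=\langle h,b(m,m')\rangle\qquad\text{for all } h\in\HH_{\mc K}.
\]
Both sides are $\mc K$-antilinear in $h$, so we may take $h=\mc T_w$. By \eqref{eq:Ninv} and \eqref{eq:Tinv}
\[
\langle m\mc T_w,m'\rangle=w^{-1}\langle m,m'\mc T_w^{-1}\rangle
=w^{-1}\langle 1,b(m,m')\mc T_w^{-1}\rangle=\langle\mc T_w,b(m,m')\rangle .
\]
It follows that
\[
\pr(b(m',m)h)=\langle mh,m'\rangle^+=\langle b(m,m'),h\rangle=\pr(b(m,m')^*h).
\]
So $b$ is Hermitian, which also gives its behaviour in the first variable. Finally, composition with $\pr$ is a
bijection $\Hom_{\HH_\Omega}(\mc M,\HH_\Omega)\to\Hom_{\mc A}(\mc M,\mc A)$, and this yields the last assertion.
\end{proof}

We apply this to $\mc N$. By uniqueness $b$ is $G$-invariant. An invariant Hermitian form on $Y$ therefore
yields a $G$-invariant Hermitian form on $\mc F(Y)$, namely
\begin{equation}\label{eq:transport}
(n\otimes y,n'\otimes y')=(y,b(n,n')y') .
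\end{equation}

\begin{cor}\label{cor:forms}
Formula \eqref{eq:transport} is a bijection between the invariant Hermitian forms on $Y$ and those on
$\mc F(Y)$. It preserves nondegeneracy. The same holds for families of modules that are free of finite rank
over a commutative $\mc A^W$-algebra with a compatible involution.
\end{cor}
\begin{proof}
A sesquilinear invariant form is a homomorphism to the Hermitian dual. As $b$ is perfect on the projective
module $\mc N^K$, it identifies $\mc N^K\otimes(\text{dual of }Y)$ with the dual of $\mc N^K\otimes Y$. As $b$ is
Hermitian, this is compatible with taking adjoints. Now use Theorem \ref{thm:Sol}.a.
\end{proof}

Let $V=\mc F(Y)$ be irreducible and tempered. Both $Y$ and $V$ are unitary, and their invariant forms are unique
up to real scalars. So \eqref{eq:transport} sends a positive definite form on $Y$ to $\epsilon(V)$ times a
positive definite form on $V$, for a sign $\epsilon(V)$. If $G=M$, then $\epsilon(\sigma)=1$.

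\begin{lem}\label{lem:indep}
The sign $\epsilon(V)$ does not depend on the datum.
\end{lem}
\begin{proof}
Conjugation by a representative of an element of $W(\Sigma_\sigma)$ transports data and does not change the sign.
By Lemma \ref{lem:parabolic}.a we can therefore assume that two given data live on the same bimodule $\mc N$. Here
we use that an isomorphism $\mc N_P\to\mc N_{P'}$ matches admissible pairings, because a perfect invariant pairing
is unique up to $\mc A^\times$.

Let $\iota,\iota'$ be the two actions. They have the same image and agree on $\mc A$, so
$\iota'(\mc T_w)=\iota(\mc T_wu_w)$ with $u_w\in\mc K^\times$. From
\[
\HH_\Omega\cap\mc T_s\mc K=\phi_s\mc A\qquad\text{and}\qquad\HH_\Omega\cap\mc T_r\mc K=t_r\mc A
\]
we see that $u_w\in\mc A^\times$. The functions $\log(u_w/u_w(0))$ form an additive cocycle of $W$, hence a
coboundary. After applying an automorphism $n\mapsto ne^l$ of $\mc N$ to one datum, we may thus assume that all $u_w$
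are constant. Then
\[
\iota'(t_s)=\iota\big(u_st_s+(1-u_s)k_\alpha x_\alpha^{-1}\big),
\]
which forces $u_s=1$. For $r\in R$ we have $|u_r|=1$, because $r\mapsto|u_r|$ is a character of a finite group. So
$\iota$ and $\iota'$ differ by a $*$-isomorphism, and we may assume that $\iota=\iota'$.

By \eqref{eq:Ninv} the two pairings now differ by a $W$-invariant unit $c$ with $c^+=c$ and $c(0)>0$. The forms
\eqref{eq:transport} differ by $c(\lambda)$, where $\lambda$ is a weight of $Y$. Since $Y$ is Hermitian,
$-\lambda\in W\lambda$. Hence $c(t\lambda)$ is real and nonzero for $t\in[0,1]$, and $c(\lambda)>0$.
\end{proof}

Consequently $\epsilon$ is defined for all irreducible tempered representations of all Levi subgroups. It is
invariant under conjugation and under unitary unramified twists, since those operations transport data.

Every irreducible tempered $V$ is a summand of some $I_Q^G(\delta)$, with $\delta$ in the discrete series of a Levi
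factor $L$ of $Q$. The pair $(L,\delta)$ is unique up to conjugation \cite[III.4.1]{Wal}. Its class modulo
conjugation and unitary unramified twists is called the \emph{component} of $V$.

\begin{prop}\label{prop:comp}
In this situation $\epsilon(V)=\epsilon(\delta)$. In particular $\epsilon$ is constant on components.
\end{prop}
\begin{proof}
After a conjugation $M\subset L$ and $\delta\in\Rep(L)_\sigma$. By Lemma \ref{lem:indep} we may take $P\subset Q$.
Then $\mc N=I_Q^G(\mc N^L)$, where $\mc N^L$ is the version of $\mc N$ for $L$. Let $W^L$ be the version of $W$ for
$L$. The subalgebra
\[
\HH^L=\bigoplus\nolimits_{w\in W^L}t_w\mc A=\HH_\Omega\cap\bigoplus\nolimits_{w\in W^L}\mc T_w\mc K
\]
acts by the endomorphisms induced from $\mc N^L$. So our datum comes from a datum for $L$, and the pairing on $\mc N$
is the integral of the pairing on $\mc N^L$ over the good maximal compact subgroup.

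Let $\pr_L:\HH_\Omega\to\HH^L$ discard the $t_w$ with $w\notin W^L$. It is right $\HH^L$-linear and
$\pr\circ\pr_L=\pr$. By the uniqueness in Proposition \ref{prop:b}, applied to $\HH^L$, we find that
\begin{equation}\label{eq:bL}
\pr_L\big(b(n,n')\big)=\int b^L\big(n(g),n'(g)\big)\,dg .
\end{equation}
For the same reason $\pr_L(h^*h')$ is an $\HH^L$-valued Hermitian form on $\HH_\Omega$.

Let $Y$ be the $\HH^L$-module of $\delta$, with a positive definite form. Then
\[
(h\otimes y,h'\otimes y')=(y,\pr_L(h^*h')y')
\]
is an invariant form on $\HH_\Omega\otimes_{\HH^L}Y$. It is positive definite, because the subspaces $t_w\otimes Y$
with $w\in W/W^L$ are orthogonal copies of $Y$. By \eqref{eq:bL} its transport to
$\mc N\otimes_{\HH^L}Y=I_Q^G(\delta)$ is induced from the transported form on $\delta$. So it is $\epsilon(\delta)$
times a positive definite form. Now restrict to the summand $V$.
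\end{proof}

\section{Signature characters}\label{sec:sig}

A \emph{test module} is a finitely generated projective right $\HH_\Omega$-module $\mc P$ with a perfect
$\HH_\Omega$-valued Hermitian form. For a Hermitian $\HH$-module $Y$, formula \eqref{eq:transport} makes
$\mc P\otimes_{\HH_\Omega}Y$ into a finite dimensional Hermitian space. We write $\dim_{\mc P}Y$ for its dimension,
and $\sig_{\mc P}Y$ for its positive index minus its negative index. Two kinds of test modules matter.
\begin{itemize}
\item For a self-adjoint idempotent $e\in\C[W,\natural]$, the module $e\HH_\Omega$ with the form $h^*h'$ gives the
space $eY$.
\item For a $K$-type $\kappa$, the module $\mc N[\kappa]$ with the form $b$ gives the space $\mc F(Y)[\kappa]$.
\end{itemize}
We endow the tempered modules $Y_j$ with positive definite forms and abbreviate $\epsilon_j=\epsilon(V_j)$. The next
result is Vogan's signature theorem \cite{Vog,BaMo1}. We include the proof, because we need it for all test modules
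simultaneously.

\begin{prop}\label{prop:Vogan}
Let $Y$ be a finite dimensional $\HH$-module with real weights.
\enuma{
\item There are unique integers $m_j(Y)$ such that $\dim_{\mc P}Y=\sum_jm_j(Y)\dim_{\mc P}Y_j$ for all $\mc P$. If
$\mc F(Y)=I_Q^G(\tau\otimes e^\nu)$ with $\tau$ tempered and $\nu$ real, then $m_j(Y)$ is the multiplicity of $V_j$ in
$I_Q^G(\tau)$.
\item If $Y$ has a nondegenerate invariant Hermitian form, then there are unique integers $s_j(Y)$ such that
$\sig_{\mc P}Y=\sum_js_j(Y)\,\sig_{\mc P}Y_j$ for all $\mc P$.
}
\end{prop}
\begin{proof}
Uniqueness follows from Theorem \ref{thm:temp}.b. Let $\mc R$ be the principal ideal domain of complex valued real
analytic functions on $[0,1]$. For irreducible tempered $\tau$, let $\lambda_\tau$ be the real part of its cuspidal
support. It is orthogonal to $\nu$, so the cuspidal supports $\lambda_\tau+t\nu$ of the representations
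$I_Q^G(\tau\otimes e^{t\nu})$ with $t\in[0,1]$ stay in $\Omega$. By Theorem \ref{thm:Sol}.a this family corresponds to
an $\HH_\Omega$-module $\mc Y$ which is free over $\mc R$. Then $\mc P\otimes\mc Y$ is free over $\mc R$, so
$\dim_{\mc P}$ is constant along the family. Standard representations span the Grothendieck group, and (a) follows.

For (b), note that an isotropic submodule $Y'$ allows us to replace $Y$ by $Y'^\perp/Y'$ without changing any
signature. So we may assume that $Y$ is irreducible. Let $(Q,\tau,\nu)$ be the Langlands data of $\mc F(Y)$. The number
$|\lambda_\tau|$ takes only finitely many values, by Theorem \ref{thm:temp}.b, and we use downward induction on it.
There is nothing to prove if $\nu=0$.

As $\mc F(Y)$ is Hermitian, $(Q,\tau,\nu)$ is conjugate to $(\bar Q,\tau,-\nu)$. The long intertwining operator then
provides an invariant form on the family $I_Q^G(\tau\otimes e^{t\nu})$, which is nondegenerate for all but finitely many
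$t$. After rescaling it is Hermitian, $\mc R$-valued and nonzero at every $t$. Corollary \ref{cor:forms} transports it
to $\mc Y$.

Let $\gr^i_t$ be the layers of the Jantzen filtration of $\mc Y$ at $t$, with their nondegenerate forms. The functor
$\mc P\otimes-$ is exact and commutes with Hermitian duals, so it respects Jantzen filtrations. The signature of
$\mc P\otimes\mc Y$ just to the right or left of $t$ is $\sum_i(\pm1)^i\sig_{\mc P}\gr_t^i$. Hence
\[
\sig_{\mc P}\gr^0_1=\sum_{i\geq0}\sig_{\mc P}\gr^i_0+2\sum_{0<t<1}\ \sum_{i\text{ odd}}\sig_{\mc P}\gr^i_t
-\sum_{i\geq1}(-1)^i\sig_{\mc P}\gr^i_1 .
\]
For $t>0$ the layer $\gr_t^0$ corresponds to the Langlands quotient. In particular $\gr^0_1$ is $Y$, with a real multiple
of the given form. The layers at $t=0$ are tempered. A constituent of $\gr^i_t$ with $t>0$ and $i>0$ has Langlands data
$(Q',\tau',\nu')$ with $|\nu'|<t|\nu|$ \cite[VII.4]{Ren}. Since
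\[
|\lambda_{\tau'}|^2+|\nu'|^2=|\lambda_\tau|^2+t^2|\nu|^2 ,
\]
we have $|\lambda_{\tau'}|>|\lambda_\tau|$, and the induction hypothesis applies.
\end{proof}

With the two kinds of test modules we obtain, for $V=\mc F(Y)$:
\begin{align}
\dim Y&=\sum\nolimits_jm_j\dim Y_j, & \sig\,Y&=\sum\nolimits_js_j\dim Y_j, \label{eq:Hside}\\
\dim V[\kappa]&=\sum\nolimits_jm_j\dim V_j[\kappa], & \sig\,V[\kappa]&=\sum\nolimits_j\epsilon_js_j\dim V_j[\kappa].
\label{eq:Gside}
\end{align}
Moreover Theorem \ref{thm:temp}.b, applied to the spaces $eY$, shows that
\begin{equation}\label{eq:pos}
\text{if the form on $Y$ is positive definite, then $s_j=m_j$ for all $j$.}
\end{equation}
On the side of $G$ we cannot argue like this, because the $V_j$ need not be linearly independent on compact subgroups.
Lemma \ref{lem:Ktypes} is a substitute. It relies on the trace Paley--Wiener theorem for compact elements.

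\begin{thm}\label{thm:rigid} \textup{\cite{Dat1,CiHe}}
Let $\ell$ be a linear form on the Grothendieck group of $G$, supported on finitely many Bernstein blocks. Suppose that
$\ell(I_Q^G(\pi\otimes\chi))$ is independent of the unramified character $\chi$, for all parabolic subgroups $Q\subset G$
and all irreducible $\pi$. Then $\ell$ is a finite linear combination of the forms $V\mapsto\dim V[\kappa]$.
\end{thm}

\begin{lem}\label{lem:Ktypes}
Suppose that $\sum_ja_j\dim V_j[\kappa]=0$ for all $K$-types $\kappa$. Then for every component $\mc D$
\[
\sum\nolimits_{j\,:\,V_j\in\mc D}a_j\dim Y_j=0 .
\]
\end{lem}
\begin{proof}
For an irreducible tempered representation $V$ of $G$, let $\ell(V)$ be the length of $r_{\bar P}V$ if $V\in\mc D$, and $0$
otherwise. We extend $\ell$ to the basis of standard representations by
$\ell(I_Q^G(\tau\otimes e^\nu))=\ell(I_Q^G(\tau))$. This equation then holds for all real $\nu$: we can make $\nu$ dominant
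by a conjugation and induce in stages.

For a unitary unramified $\chi$, all constituents of $I_Q^G(\tau\otimes\chi)$ lie in one component, which does not depend on
$\chi$. By the geometric lemma the length of its Jacquet module does not depend on $\chi$ either. Thus $\ell$ is constant on
the families $I_Q^G(\tau\otimes\chi)$ with $\tau$ tempered and $\chi$ unramified. The Langlands classification for Levi
subgroups extends this to all the families in Theorem \ref{thm:rigid}. Hence $\sum_ja_j\ell(V_j)=0$, and we conclude with
Lemma \ref{lem:parabolic}.b.
\end{proof}

\section{Standard representations}\label{sec:standard}

\begin{thm}\label{thm:standard}
Let $V=\mc F(Y)$ be an irreducible standard representation. The following are equivalent:
\begin{enumerate}[\textup{(}i\textup{)}]
\item $V$ is unitary,
\item $Y$ is a unitary $\HH$-module,
\item $Y$ is unitary as a module of $\HH(\Sigma_\sigma,k)$.
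\end{enumerate}
\end{thm}
\begin{proof}
Conjugation by $t_r$ is a $*$-automorphism of $\HH(\Sigma_\sigma,k)$. So averaging over $R$ shows that (iii) implies (ii), and
the converse is trivial.

Write $V=I_Q^G(\tau\otimes e^\nu)$. All constituents of $I_Q^G(\tau)$ lie in one component $\mc D_0$. By Proposition
\ref{prop:Vogan}.a, $m_j=0$ unless $V_j\in\mc D_0$. By Proposition \ref{prop:comp}, $\epsilon$ takes a constant value
$\epsilon_{\mc D}$ on each component $\mc D$.

Suppose that $Y$ has a positive definite form. Then \eqref{eq:pos} and \eqref{eq:Gside} give
$\sig\,V[\kappa]=\epsilon_{\mc D_0}\dim V[\kappa]$ for all $\kappa$. So the transported form on $V$ is definite.

Conversely, suppose that $V$ has a positive definite form, and give $Y$ the corresponding form from Corollary \ref{cor:forms}.
By \eqref{eq:Gside} we can apply Lemma \ref{lem:Ktypes} with $a_j=\epsilon_js_j-m_j$. For every $\mc D$ this yields
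\[
\sum\nolimits_{V_j\in\mc D}s_j\dim Y_j=\epsilon_{\mc D}\sum\nolimits_{V_j\in\mc D}m_j\dim Y_j .
\]
The right hand side vanishes unless $\mc D=\mc D_0$. Summing over $\mc D$ and using \eqref{eq:Hside}, we find
$\sig\,Y=\epsilon_{\mc D_0}\dim Y$. So the form on $Y$ is definite.
\end{proof}

\begin{cor}\label{cor:generic}
Let $F$ have characteristic zero and let $G$ be quasi-split. Then the conditions in Theorem \ref{thm:standard} are equivalent
for every generic irreducible representation $V=\mc F(Y)$.
\end{cor}
\begin{proof}
By the standard module theorem \cite{HeMu,HeOp}, a standard representation with a generic Langlands quotient is irreducible.
\end{proof}

Theorem \ref{thm:standard} applies in particular to every irreducible $I_P^G(\sigma_\nu)$, whether or not $\sigma$ is generic.
Such a representation is unitary if and only if $\HH\otimes_S\C_\nu$ is.

\section{Aubert duality and the signs}\label{sec:Aubert}

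Let $\hat V$ be the Aubert dual of an irreducible $V\in\Rep(G)_\sigma$, and let $d_G$ be the corank of $M$ in $G$. By
\cite{Aub}, $\hat V$ is irreducible and has the same cuspidal support as $V$. In the Grothendieck group
\begin{equation}\label{eq:Aub}
\hat V=(-1)^{d_G}V+\sum\nolimits_{Q\neq G}\pm I_Q^G\,r_QV\qquad\text{and}\qquad r_P\hat V=r_{\bar P}V .
\end{equation}

For a real linear function $x\in S$ put $\tilde x=(x-x^*)/2$. The $\tilde x$ and the $t_w$ generate $\HH$. Conjugation by $t_w$
sends $\tilde x$ to $\widetilde{w(x)}$, and the commutators $[\tilde x,\tilde x']$ are linear combinations of products of two
reflections. Hence
\[
\tilde x\mapsto\tilde x,\qquad t_w\mapsto\det\nolimits_{\mf a^*}(w)\,t_w
\]
defines a $*$-automorphism of $\HH$. We denote the twist of a module $Y$ by it as $Y^\sharp$. Clearly $Y^\sharp$ is unitary if
and only if $Y$ is.

\begin{lem}\label{lem:sharp}
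If $V=\mc F(Y)$ is irreducible, then $\hat V\cong\mc F(Y^\sharp)$.
\end{lem}
\begin{proof}
Put $d=\dim\mf a^*$. By the duality theorem of Schneider and Stuhler \cite{ScSt,NoPr,BBK}, $\hat V$ is the unique irreducible
representation with $\Ext_G^d(V,\hat V)\neq0$. Extensions between modules of finite length can be computed after completion at a
central character, so $\mc F$ preserves them.

The module $Y$ has a Koszul resolution \cite{Chan} with terms $\HH\otimes_{\C[W,\natural]}(Y\otimes\Lambda^i\mf a_\C)$, whose
differentials are given by the $\tilde x$. It is constructed there for $\HH(\Sigma_\sigma,k)$, and it is equivariant for $R$. The
dual of the top cohomology $\Ext^d_\HH(Y,Y')$ consists of the $\C[W,\natural]$-maps $Y'\to Y\otimes\det$ that commute with all
$\tilde x$. That is $\Hom_\HH(Y',Y^\sharp)$.
\end{proof}

\begin{thm}\label{thm:plus}
Suppose that $\epsilon(\delta)=1$ for every Levi subgroup $L\supset M$ and every discrete series representation
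$\delta\in\Rep(L)_\sigma$. Let $V=\mc F(Y)$ be irreducible. Then $V$ is unitary if and only if $Y$ is unitary, and if and only if
$\hat V$ is unitary.
\end{thm}
\begin{proof}
By Proposition \ref{prop:comp} all $\epsilon_j$ are $1$. If $Y$ is positive definite, then so is $V$, by \eqref{eq:pos} and
\eqref{eq:Gside}. If $V$ is positive definite, then \eqref{eq:Gside} and Lemma \ref{lem:Ktypes} give
$\sum_j(s_j-m_j)\dim Y_j=0$. By \eqref{eq:Hside} this says that $Y$ is positive definite. The statement about $\hat V$ follows
with Lemma \ref{lem:sharp}.
\end{proof}

The idea of the next proof is that $Y^\sharp$ is unitary whenever $Y$ is tempered. A wrong sign for $\mc F(Y)$ would make the form
on its Aubert dual too negative.

\begin{thm}\label{thm:minus}
Suppose that the hypothesis of Theorem \ref{thm:plus} holds for all $L\neq G$. Let $\delta\in\Rep(G)_\sigma$ be a discrete series
representation with $\epsilon(\delta)=-1$. Then $d_G$ is even and positive, and
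\[
\dim\hat\delta[\kappa]\geq\dim\delta[\kappa]\qquad\text{for all $K$-types }\kappa .
\]
\end{thm}
\begin{proof}
We have $d_G>0$, because $\epsilon=1$ when $G=M$. Write $\delta=\mc F(Y)$ and give $Y^\sharp$ a positive definite form. By
\eqref{eq:pos}, $s_j(Y^\sharp)=m_j(Y^\sharp)$ for all $j$.

A properly induced representation is a linear combination of representations $I_Q^G(\tau\otimes e^\nu)$ with $Q\neq G$. By
Proposition \ref{prop:Vogan}.a it contributes to $m_j$ only if $V_j$ is not in the discrete series. For such $j$ we have
$\epsilon_j=1$, by assumption and Proposition \ref{prop:comp}. So by \eqref{eq:Aub} and Lemma \ref{lem:sharp}, the only term with
$\epsilon_j=-1$ in \eqref{eq:Gside} for $\hat\delta$ is $\delta$, with coefficient $(-1)^{d_G}$. Therefore
\[
\sig\,\hat\delta[\kappa]=\dim\hat\delta[\kappa]-2(-1)^{d_G}\dim\delta[\kappa].
\]
A signature is at most the dimension in absolute value, so
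\[
0\leq(-1)^{d_G}\dim\delta[\kappa]\leq\dim\hat\delta[\kappa]\qquad\text{for all }\kappa . \qedhere
\]
\end{proof}

Applied to Levi subgroups, Theorems \ref{thm:plus} and \ref{thm:minus} give Theorem \ref{thm:E}.

\section{Principal series}\label{sec:ps}

Now let $M$ be a minimal Levi subgroup, so that $M^1$ is compact. We will show that the multiplicities of finitely many $K$-types
determine a product of exponents of the Jacquet module, and that this contradicts the inequality in Theorem \ref{thm:minus}. The
representations $i(\tau)$ below come from the work of Dat \cite{Dat2} and of Crisp, Meir and Onn \cite{CMO}. The proof of Lemma
\ref{lem:wall} is modelled on the arguments of Howlett and Lehrer for finite reductive groups \cite{HoLe}.

We write $e_H$ for the normalized Haar measure of a compact group $H$. Let $J=\bar U_JHU_J$ be a compact group with an Iwahori
decomposition, and let $\tau,\tau'$ be irreducible representations of $H$. Since $J$ is a single double coset for $HU_J$ and
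$H\bar U_J$,
\begin{equation}\label{eq:Mackey}
\Hom_J\big(\Ind_{HU_J}^J\tau,\Ind_{H\bar U_J}^J\tau'\big)=\Hom_H(\tau,\tau').
\end{equation}
So exactly one irreducible representation $i(\tau)$ of $J$ contains $\tau$ both in its $U_J$-invariants and in its
$\bar U_J$-invariants, and it does so with multiplicity one. Let $e_\tau$ be the central idempotent of $\tau$. The nonzero
distribution $e_{U_J}e_{\bar U_J}e_\tau$ kills all other irreducible representations of $J$, so it does not kill $i(\tau)$.

Let $x$ be a point of the apartment of $M$ that does not lie on a wall. Let $J_x$ be the product of $M^1$ and the Iwahori subgroup
at $x$. It has an Iwahori decomposition with respect to every parabolic subgroup containing $M$. In particular
$J_x=\bar U_xM^1U_x$ with $U_x=U\cap J_x$. An irreducible representation $\tau$ of $M^1$ thus gives a representation $i_x(\tau)$
of $J_x$.

\begin{lem}\label{lem:ix}
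The representation $i_x(\tau)$ does not depend on the minimal parabolic subgroup $P$ with Levi factor $M$.
\end{lem}
\begin{proof}
It suffices to compare adjacent $P$ and $P'$. They lie in a parabolic subgroup $Q$ with a Levi factor $L\supset M$ of semisimple
rank one. The groups $P\cap L$ and $P'\cap L$ are opposite in $L$, so they define the same representation $\tau_L$ of $J_x\cap L$.
Apply the construction to $\tau_L$ and the Iwahori decomposition for $Q$. The result contains $\tau$ in its invariants under each
of $U_x,\bar U_x,U'_x,\bar U'_x$. So it equals $i_x(\tau)$ for both $P$ and $P'$.
\end{proof}

For a smooth representation $V$ put $V_x=\Hom_{J_x}(i_x(\tau),V)$. Restriction to the copy of $\tau$ in $i_x(\tau)^{U_x}$ is an
isomorphism
\[
V_x\cong\Hom_{M^1}\big(\tau,e_{U_x}e_{\bar U_x}V\big).
\]
Let $x$ and $x'$ lie in adjacent alcoves, with $U_x\subset U_{x'}$ and $\bar U_x\supset\bar U_{x'}$. From
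$e_{U_{x'}}e_{U_x}e_{\bar U_x}=e_{U_{x'}}e_{\bar U_{x'}}e_{\bar U_x}$ we see that $e_{U_{x'}}$ defines a map $V_x\to V_{x'}$.

The groups $J_x$ and $J_{x'}$ generate a compact group $\tilde J=J_x\sqcup J_xnJ_x$. Here $n\in N_G(M)$ acts as the reflection in
the common wall, and $nJ_xn^{-1}=J_{x'}$. We write $E_x=\Ind_{J_x}^{\tilde J}i_x(\tau)$, so that $V_x=\Hom_{\tilde J}(E_x,V)$, and
likewise for $x'$.

\begin{lem}\label{lem:wall}
The map $V_x\to V_{x'}$ is induced by an isomorphism $T:E_{x'}\to E_x$. In particular it is bijective.
\end{lem}
\begin{proof}
The map is natural for $\tilde J$-representations $V$, so it comes from some $T\in\Hom_{\tilde J}(E_{x'},E_x)$. Taking $V=E_x$ shows
that $T$ is supported on the single double coset $J_{x'}J_x$. It is nonzero, because the translates of $i_x(\tau)\subset E_x$ under
$U_{x'}/U_x$ are linearly independent.

Put $J=J_x\cap J_{x'}=\bar U_{x'}M^1U_x$. The representation $i_x(\tau)$ embeds in $\Ind_{M^1\bar U_x}^{J_x}\tau$, whose restriction
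to $J$ is $\Ind_{M^1\bar U_{x'}}^J\tau$. Similarly the restriction of $i_{x'}(\tau')$ to $J$ embeds in $\Ind_{M^1U_x}^J\tau'$. By
\eqref{eq:Mackey}
\[
\dim\Hom_J\big(i_x(\tau),i_{x'}(\tau')\big)\leq\dim\Hom_{M^1}(\tau,\tau').
\]
By Lemma \ref{lem:ix}, the conjugate of $i_x(\tau)$ by $n$ is $i_{x'}({}^n\tau)$. So the double coset $J_xnJ_x$ supports a subspace
of $\End_{\tilde J}(E_x)$ of dimension at most one, and this subspace is zero if ${}^n\tau\not\cong\tau$. In that case $E_x$ and
$E_{x'}$ are irreducible, and we are done.

If ${}^n\tau\cong\tau$, then $n$ identifies $E_{x'}$ with $E_x$, and $T$ becomes a nonzero endomorphism supported on $J_xnJ_x$. Now
$\{1,T\}$ is a basis of $\End_{\tilde J}(E_x)$, and the adjoint $T^*$ is a multiple of $T$. The coefficient of $1$ in $T^*T$ is
positive. So $T$ satisfies a quadratic equation with nonzero constant term, and it is invertible.
\end{proof}

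\begin{prop}\label{prop:asym}
Let $G\neq M$ and let $\delta$ be a discrete series representation of $G$ with $r_P\delta\neq0$. Then there is a $K$-type $\kappa$ with
$\dim\delta[\kappa]>\dim\hat\delta[\kappa]$.
\end{prop}
\begin{proof}
Choose $\tau$ occurring in $r_P\delta$, and write $X^\tau=\Hom_{M^1}(\tau,X)$. Let $a$ be an element of the split centre of $M$ which
strictly expands $U$. Take $x$ generic, so that the ray from $x$ through $ax$ crosses the walls one at a time. Along this ray the groups
$U_{x'}$ increase and exhaust $U$, while the $\bar U_{x'}$ shrink to $\{1\}$.

For any admissible $V$ the projection $V_x\to(V_U)^\tau$ is bijective. Indeed, an element of the kernel is killed by some $e_{U_{x'}}$,
so it is zero by Lemma \ref{lem:wall}. Every element of $(V_U)^\tau$ has a representative fixed by some $\bar U_{x'}$. So it comes from
$V_{x'}$, and hence from $V_x$. The same holds for $\bar P$. By Lemma \ref{lem:ix} and \eqref{eq:Aub}
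\begin{equation}\label{eq:samedim}
\dim\hat\delta_{x'}=\dim(r_P\hat\delta)^\tau=\dim(r_{\bar P}\delta)^\tau=\dim\delta_{x'}>0
\end{equation}
for every $x'$ off the walls.

Let $x=x_0,x_1,\ldots,x_N=ax$ represent the successive alcoves on the segment from $x$ to $ax$. Let
$\Phi_i:V_{x_{i-1}}\to V_{x_i}$ be the maps of Lemma \ref{lem:wall} for $P$, and let $\Psi_i:V_{x_i}\to V_{x_{i-1}}$ be those for
$\bar P$. The element $a$ identifies $V_x$ with $V_{ax}$. With this identification $\Phi_N\cdots\Phi_1$ is the action of $a^{-1}$ on
$(r_PV)^\tau$, and $\Psi_1\cdots\Psi_N$ is the action of $a$ on $(r_{\bar P}V)^\tau$, both up to nonzero scalars that do not depend on
$V$. Hence there is a constant $C\neq0$ such that
\begin{equation}\label{eq:det}
\Delta(V):=\det\big(a^{-1}\mid(r_PV)^\tau\big)\,\det\big(a\mid(r_{\bar P}V)^\tau\big)
=C^{\dim V_x}\prod\nolimits_{i=1}^N\det(\Psi_i\Phi_i).
\end{equation}
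The operator $\Psi_i\Phi_i$ comes from an automorphism of the representation $E_{x_{i-1}}$ of the compact group at the $i$-th wall. So
its determinant depends only on the multiplicities in $V$ of the irreducible constituents of $E_{x_{i-1}}$.

Suppose that $\dim\hat\delta[\kappa]\geq\dim\delta[\kappa]$ for all $\kappa$. By \eqref{eq:samedim}, equality then holds for all
constituents of all the $E_{x_{i-1}}$. So \eqref{eq:det} gives $\Delta(\hat\delta)=\Delta(\delta)$. On the other hand
$\Delta(\hat\delta)=\Delta(\delta)^{-1}$ by \eqref{eq:Aub}, and $|\Delta(\delta)|<1$ by Casselman's criterion for square-integrability.
This is a contradiction.
\end{proof}

\begin{thm}\label{thm:ps}
Let $M$ be a minimal Levi subgroup of $G$ and let $V=\mc F(Y)\in\Rep(G)_\sigma$ be irreducible. Then $V$ is unitary if and only if $Y$
is unitary, and if and only if $\hat V$ is unitary.
\end{thm}
\begin{proof}
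The group $M$ is also a minimal Levi subgroup of every Levi subgroup $L\supset M$. By induction on $L$, Theorem \ref{thm:minus} and
Proposition \ref{prop:asym} show that $\epsilon(\delta)=1$ for all discrete series representations $\delta\in\Rep(L)_\sigma$. Now apply
Theorem \ref{thm:plus}.
\end{proof}

\end{document}
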